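\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\N}{\mathbb N}\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}\newcommand{\R}{\mathbb R}
\newcommand{\F}{\mathbb F}
\newcommand{\cA}{\mathcal A}\newcommand{\cB}{\mathcal B}
\newcommand{\cF}{\mathcal F}\newcommand{\cH}{\mathcal H}
\newcommand{\cM}{\mathcal M}\newcommand{\cY}{\mathcal Y}
\newcommand{\cZ}{\mathcal Z}
\DeclareMathOperator{\st}{st}

\title{Rado's boundedness conjecture fails\\ in four variables}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
For every $k$ we construct a linear homogeneous equation in four variables
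which is not partition regular, but has a monochromatic solution in every
$k$-coloring of the natural numbers. Together with a theorem of Fox and
Kleitman, this decides Rado's boundedness conjecture for each number of
variables: it holds if and only if there are at most three. We also show that
the modular analogue of the conjecture fails already in three variables.
\end{abstract}

\section{Introduction}

\subsection{Degree of regularity of linear equations}

Consider an equation
\begin{equation}\label{general}
a_1x_1+\dots+a_dx_d=0
\end{equation}
with non-zero rational coefficients.

\begin{definition}
The equation is \textbf{$k$-regular} if every coloring of $\N$ with $k$ colors
has a monochromatic solution. It is \textbf{regular} if it is $k$-regular for
all $k$.
\end{definition}

By Rado's theorem \cite{rado}, (\ref{general}) is regular if and only if some
non-empty set of its coefficients has sum zero. For example, $x+y=z$ is
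regular, while $x=2y$ is not even $2$-regular. There are also intermediate
cases. Alexeev and Tsimerman \cite{AT} and Golowich \cite{golowich} gave
equations in $d$ variables which are $(d-1)$-regular and not $d$-regular. In
these examples every additional color costs an additional variable. In 1933
Rado conjectured that some such cost is unavoidable:

\smallskip\noindent
\textit{For every $d$ there is $k(d)$ such that each $k(d)$-regular equation
in $d$ variables is regular.}

\smallskip\noindent
This is \emph{Rado's boundedness conjecture}. It is easy for $d\le2$. Fox and
Kleitman \cite{FK} proved it for $d=3$, with $k(3)=24$, and this is the only
non-trivial case that we have found in the literature (see
\cite{green,milicevic}). They also proposed a modular analogue
\cite[Conjecture 5]{FK}. For a prime modulus $p$, the question is whether
$\F_p\setminus\{0\}$ has a coloring without monochromatic solutions, with a
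number of colors depending only on $d$, whenever no non-empty set of
coefficients sums to zero modulo $p$.

\subsection{Weak mixing sets and chains}

Fish \cite{fish} studied linear equations within
weak mixing sets. He showed that, apart from positivity, such sets can avoid a
linear system only because of a relation $ax=by+c$ between two variables. When
$a\ne b$, he avoids such a relation by following each integer along its chain
back to an ancestor and letting membership alternate along the chain.

Our proof echoes both sides of this dichotomy, for arbitrary colorings and the equation
$x_1+x_2=sy$ with a very large $s$. The weakly mixing part of a coloring has no
effect on a typical sum $x_1+x_2$. What remains is a cover of a compact abelian
group by closed sets. Alternation along the chains $y,sy,s^2y,\dots$ cannot be
read off from finitely many coordinates of that group, because of Ramsey's
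theorem. The main difficulty is that the cover may depend on infinitely many
coordinates. We overcome it with the Borsuk--Ulam theorem, which applies since
$x_1$ and $x_2$ have equal coefficients.

Two obstructions survive: the size of an integer, and its residues modulo
values of polynomials at $s$. A single additional variable removes both.

\subsection{Solvability of non-regular equations within one color}

Our main result is the following.

\begin{theorem}\label{main}
For every $k$ there are $R,s_0\in\N$ with the following property. Let
$s\ge s_0$ be an integer, let $Q=(s!)!$, let $T>Q^2$ be coprime to $Q$, and put
$M=(T/Q)^R$. Then the equation
\begin{equation}\label{eq}
x_1+x_2+(M-s)x_3=Mx_4
\end{equation}
is $k$-regular.
\end{theorem}

For $s\ge3$ the equation (\ref{eq}) is not regular. Indeed, a non-empty sum of
some of the coefficients $1,1,M-s,-M$ is positive if it omits $-M$, and is at
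most $2-s$ otherwise. We obtain a complete answer to Rado's question.

\begin{corollary}\label{all}
Rado's boundedness conjecture holds for equations in $d$ variables if and only
if $d\le3$.
\end{corollary}

In prime fields the threshold is lower by one.

\begin{theorem}\label{modular}
For every $k$, every sufficiently large $s$ and every prime $p>((s!)!)^2$, each
$k$-coloring of $\F_p\setminus\{0\}$ has a monochromatic solution of $x+y=sz$.
\end{theorem}

The proof uses an ultraproduct and gives no bound for $s_0$. Besides classical
dimension theory, it relies on Gowers' Ramsey theorem \cite{gowers} and on a
theorem of Banakh, Jab\l o\'nska and Jab\l o\'nski on sums of continua
\cite{BJJ}. The passage to a compact group is the limit form of arithmetic
regularity, as in \cite{szegedy}. Our use of Ramsey's theorem is the shift
graph argument of Erd\H os and Hajnal \cite{EH}. Borsuk--Ulam obstructions
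were brought into additive coloring problems by K\v r\'\i\v z \cite{kriz}; see
\cite{LWYZ} for related recent work on equations in $\F_p$. The small sets of
Section \ref{top} are modelled on the $Z_n$-sets of infinite-dimensional
topology \cite{BCK}.

In Section \ref{solv} we deduce Theorem \ref{main} from a proposition on closed
covers of $\R^\N$, which is proved in Section \ref{top}. Section \ref{comp}
contains the proofs of Corollary \ref{all} and Theorem \ref{modular}.
Technical lemmas are left to the Appendix.

\section{Proof of Solvability}\label{solv}

\noindent\textbf{Notation:} \textit{We write $[k]=\{1,\dots,k\}$. The space
$X=\R^\N$ has the product topology. We denote by $\R^m\subset X$ the span of
the first $m$ coordinate vectors, and by $X_{>m}$ the subspace on which the
first $m$ coordinates vanish. A linear homeomorphism $S$ of $X$ is
\textbf{aperiodic} if $\lambda\circ f(S)\neq0$ for every non-zero continuous
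linear functional $\lambda$ and every non-zero real polynomial $f$.}

\smallskip
The topological part of the proof is contained in the next statement.

\begin{prop}\label{covers}
For every $k$ there is $R$ with the following property. Let $S$ be aperiodic,
and for each $n\in[R]$ let $L^n_1,\dots,L^n_k$ be closed sets covering $X$.
Then there are $n<n'$, $j\in[k]$, $\zeta\in L^n_j$ and
$\upsilon\in L^{n'}_j$ such that $S\upsilon-\zeta$ is an interior point of
$L^n_j$.
\end{prop}

We postpone its proof and derive Theorem \ref{main}, with the same $R$.

\subsection{The limit setting}

Suppose that no $s_0$ works. An ultraproduct of a sequence of counterexamples
gives an infinite $s\in{}^*\N$, corresponding $Q,T,M$, and an internal coloring
$c:{}^*\N\to[k]$ with no monochromatic solution of (\ref{eq}). Put
$\delta=Q/T$. The equation reads
\begin{equation}\label{eq2}
x_1+x_2=sx_3+\delta^{-R}(x_4-x_3).
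\end{equation}
We use countable saturation, the standard part $\st$ and Loeb measure.
Characters take values in $\R/\Z$. A character of a subgroup of ${}^*\Z$ is
\emph{elementary} if it has the form $x\mapsto\st(\alpha x\bmod1)$ with
$\alpha\in{}^*\R$.

The number $s$ is transcendental over $\Q$. For every standard non-zero integer
polynomial $f$ we have $|f(s)|\le s!$, so $f(s)$ divides $Q$. For standard
$n\ge0$ define the $n$-th \emph{scale} by
\[
N_n=T^{s-n},\qquad
\cZ_n=\{Q^nx: x\in{}^*\Z,\ x/N_n\text{ is finite}\},
\]
and put $\tau_n(Q^nx)=\st(x/N_n)$. Since $Q^nN_n=\delta^nN_0$ and
$\delta<1/Q$, we have
\begin{equation}\label{nested}
r\cZ_{n+1}\subset\ker\tau_n\subset\cZ_n\qquad\text{for all }r\in\Q(s).
\end{equation}
Put
\begin{align*}
\cY&=\{x: rx\in\cZ_R\text{ for all }r\in\Q(s)\},\\
\cM&=\{x\in\cZ_0: T^e\mid x\text{ for all standard }e\}.
\end{align*}
Then $\cY$ is a vector space over $\Q(s)$, it contains $\cZ_{R+1}$, and
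$\tau_0,\dots,\tau_R$ vanish on it. It is defined by the countably many
internal conditions $rx\in Q^R\,{}^*\Z$, $|rx|\le Q^RN_R$. Also,
$\delta^n\cM=\cM\cap\cZ_n$. By the Chinese remainder theorem $\cZ_{R+1}$ meets
every residue class modulo $T^{\lfloor s/2\rfloor}$. Hence
\begin{equation}\label{split}
\cZ_n=\delta^n\cM+\cY\qquad(0\le n\le R).
\end{equation}

For $n\in[R]$ apply Lemma \ref{fourier} of the Appendix, modulo $N_n$, to the
sets $\{1\le x\le N_n/2: c(Q^nx)=j\}$. After rescaling by $Q^n$ we obtain a
homomorphism $\rho_n$ of $\cZ_n$ onto a compact abelian group $G_n$ with an
invariant metric. We also obtain closed sets $K^n_j\subset G_n$ and open sets
$O^n_j$ whose closures are $K^n_j+K^n_j$. Call $x\in\cZ_n$ \emph{typical} if
$0<\tau_n(x)<1/2$ and $x/Q^n$ is outside the exceptional null set of that
lemma. For typical $x$,
\begin{gather}
\rho_n(x)\in K^n_{c(x)},\label{typ1}\\
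\rho_n(x)\in O^n_j\ \Longrightarrow\ x=x_1+x_2
\text{ with }c(x_1)=c(x_2)=j.\label{typ2}
\end{gather}
Here the congruence supplied by the lemma is an equality, because both of its
sides lie in $[1,N_n]$.

The characters of $\cY$ form a vector space over $\Q(s)$, with
$(r\theta)(x)=\theta(rx)$. Let $V$ be the subspace spanned by the non-zero
character $\st(x/T\bmod1)$ and by the restrictions to $\cY$ of all
$\theta\circ\rho_n$, where $\theta\in\widehat{G_n}$ and $n\in[R]$. It is
countable and consists of elementary characters. Let $G=\widehat V$. By Lemma
\ref{closed} the evaluation map $\pi:\cY\to G$ is onto. There are continuous
homomorphisms $\iota_n:G\to G_n$ with $\iota_n\pi=\rho_n$ on $\cY$. By a
\emph{tail} we mean the annihilator $H\subset G$ of a finite-dimensional
$\Q$-subspace of $V$.

\begin{prop}\label{limit}
There are colorings $\chi_1,\dots,\chi_R:\cY\to[k]$ such that:

\noindent\textup{(a)} $\rho_n(z)\in K^n_{\chi_n(z)}$ for all $n$ and $z$;

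\noindent\textup{(b)} if $n<n'$ and $\chi_n(z)=\chi_{n'}(y)=j$, then for every
tail $H$
\[
\rho_n(sy-z)+\iota_n(H)\not\subset K^n_j .
\]
\end{prop}

\begin{proof}[Proof of Theorem \ref{main}]
Choose a $\Q$-basis $\theta_1,\theta_2,\dots$ of $V$ and identify
$\operatorname{Hom}(V,\R)$ with $X$. Let $\exp:X\to G$ be reduction modulo
$1$, and put $(S\xi)(\theta)=\xi(s\theta)$. The dual of $X$ is
$V\otimes_\Q\R$, which is a torsion-free module over the polynomial ring
$\R[s]$. So $S$ is aperiodic.

Let $A^n_j=\exp^{-1}\big(\pi(\chi_n^{-1}(j))\big)$, and let $L^n_j$ be its
closure. For each $n$ these sets cover $X$, since $\pi$ is onto. By (a),
\begin{equation}\label{inside}
\iota_n(\exp L^n_j)\subset K^n_j.
\end{equation}
Take $n<n'$, $j$, $\zeta$, $\upsilon$ from Proposition \ref{covers}. Its
conclusion survives small changes of $\zeta$ and $\upsilon$. So we may assume
that $\exp\zeta=\pi(z)$ and $\exp\upsilon=\pi(y)$, where
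$\chi_n(z)=\chi_{n'}(y)=j$. For some $m$ we have
$S\upsilon-\zeta+X_{>m}\subset L^n_j$. The annihilator of $\exp X_{>m}$ is the
$\Q$-span of $\theta_1,\dots,\theta_m$, so the closure of $\exp X_{>m}$ is a
tail $H$. Now (\ref{inside}) gives $\rho_n(sy-z)+\iota_n(H)\subset K^n_j$,
contrary to (b).
\end{proof}

\subsection{Chains which end in a tail}

We turn to the lemmas needed for Proposition \ref{limit}. Fix a
finite-dimensional $\Q$-subspace $W\subset V$ and its tail $H$. Put
$\cH=\pi^{-1}(H)$ and $\cH'=\cH\cap s^{-1}\cH$. The first lemma concerns
chains of ratio $s$, and the second concerns chains of ratio $\delta$.

\begin{lemma}\label{schain}
There is $b\in\N$ such that the group $\cA=\cH\cap s^{-2b}\cH$ satisfies
$s^b\cA+\cH'=\cY$.
\end{lemma}

\begin{proof}
The group $\cH'$ is the annihilator in $\cY$ of $W'=W+sW$. Choose a
$\Q(s)$-basis of the span of $W'$ in which all elements of $W'$ have polynomial
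coordinates. Let $b$ exceed the degrees of these polynomials. Then the sum
$W'+s^bW'+s^{2b}W'$ is direct. Given $x\in\cY$, there is therefore a character
of $V$ which vanishes on $W'+s^{2b}W'$ and sends $s^b\theta$ to $\theta(x)$ for
$\theta\in W'$. Write it as $\pi(a)$. Then $a\in\cA$ and $x-s^ba\in\cH'$.
\end{proof}

\begin{lemma}\label{dchain}
There is a standard $\ell>2R$ such that the group
\[
\cB=\{g\in\cM:\delta^eg\in\cH\text{ for }\ell-R<e\le\ell\}
\]
satisfies $\delta^n\cB+\cY=\cZ_n$ for $0\le n\le R$.
\end{lemma}

\begin{proof}
The group $\cM'=\cM\cap\cY$ is divisible, and it contains both $\delta\cM'$ and
$\delta^{R+1}\cM$. Define $\psi:\cM'\to(G/H)^R$ by
$\psi(g)=(\pi(\delta^ig)+H)_{i=1}^R$. The groups $\psi(\delta^e\cM')$ decrease
with $e$. They are divisible, and they are closed by Lemma \ref{closed}. Their
annihilators are thus increasing $\Q$-subspaces of $W^R$. So the groups are
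equal from some $e_0$ on.

Put $\ell=e_0+2R+1$. If $g\in\cM$, then
$\delta^{\ell-R}g\in\delta^{e_0}\cM'$. Hence
$\psi(\delta^{\ell-R}g)=\psi(\delta^{\ell-R}g')$ for some $g'\in\cM'$, that is,
$g-g'\in\cB$. Thus $\cM=\cB+\cM'$, and (\ref{split}) completes the proof.
\end{proof}

A \emph{word} on $[m]$ is a function $\alpha$ from a subset of $[m]$ to
$\{0,\dots,\ell\}$ which attains the value $0$. We write $\alpha<\beta$ if the
domain of $\alpha$ lies entirely to the left of the domain of $\beta$. Let
$\alpha^{(i)}$ be the function $\alpha+i$, restricted to the places where it is
at most $\ell$. The following is a special case of Gowers' theorem
\cite{gowers} for $\mathrm{FIN}_{\ell+1}$, made finite by compactness. (The
usual notation uses $\ell+1-\alpha$ in place of $\alpha$.)

\smallskip\noindent
\textit{For all $\ell$ and $r$ there is $m$ such that, in every $r$-coloring of
the words on $[m]$, there are $\alpha<\beta$ for which the words $\alpha$,
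$\beta$ and $\alpha^{(i)}\cup\beta$, $0\le i\le\ell$, all have the same color.}

\begin{proof}[Proof of Proposition \ref{limit}]
Fix a finite set $\cF\subset\cY$, a tail $H$ and a standard $\eta>0$. By
compactness it is enough to define $\chi_1,\dots,\chi_R$ on $\cF$ so that (b)
holds for this $H$ and
\begin{equation}\label{aprime}
\operatorname{dist}(\rho_n(z),K^n_{\chi_n(z)})<\eta.
\end{equation}
Note here that (b) for one tail implies (b) for all larger tails.

Take $b,\ell,\cA,\cB$ from the two lemmas. Choose $m_1$ so that every
$k^{R|\cF|}$-coloring of the $2b$-element subsets of $[m_1]$ has a homogeneous
set of size $2b+1$. Let $m_2$ be given by Gowers' theorem for
$k^{R|\cF|\binom{m_1}{2b}}$ colors.

\medskip\noindent STEP 1: \textit{The configuration.}
Our parameters are $h\in\cH'$, $a_1,\dots,a_{m_1}\in\cA$ and
$g_1,\dots,g_{m_2}\in\cB$. For $I=\{i_0<\dots<i_{2b-1}\}\subset[m_1]$ and a word
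$\alpha$ on $[m_2]$ put
\[
a_I=h+\sum_{l=0}^{2b-1}s^la_{i_l},\qquad
q_n(\alpha)=\sum_{t:\ \alpha(t)+n\le\ell}\delta^{\alpha(t)+n}g_t .
\]
For $y,z\in\cF$, $1\le n<n'\le R$ and $\alpha<\beta$ define the following
elements of $\cZ_n$ (in the first line we also allow $n=R$):
\begin{align*}
p_n(z,I,\alpha)&=z+a_I+q_n(\alpha),\\
u^0_n(y,I,\alpha)&=sy+sa_I+\delta^{-R}q_{n+R}(\alpha),\\
u_{n,n'}(y,I,\alpha,\beta)&=u^0_n(y,I,\alpha)+sq_{n'}(\beta).
\end{align*}
We refer to them as the numbers $p$, $u^0$ and $u$. There are finitely many of
them. They satisfy two relations.

First, let $w=p_{n'}(y,I,\beta)$ and
$v=p_{n'}(y,I,\alpha^{(R+n-n')}\cup\beta)$. Then $v-w=q_{n+R}(\alpha)$. So,
identically in the parameters,
\begin{equation}\label{rel1}
u_{n,n'}(y,I,\alpha,\beta)=sw+\delta^{-R}(v-w).
\end{equation}
Second, let $I=\{i_0<\dots<i_{2b-1}\}$ and $I'=\{i_1<\dots<i_{2b}\}$. Then
\[
sa_{I'}-a_I=(s-1)h+s^{2b}a_{i_{2b}}-a_{i_0}\in\cH.
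\]
Also, $q_n(\alpha)-\delta^{-R}q_{n+R}(\alpha)$ is a sum of terms $\delta^eg_t$
with $\ell-R<e\le\ell$. Hence
\begin{equation}\label{rel2}
u^0_n(y,I',\alpha)-p_n(z,I,\alpha)\in sy-z+\cH.
\end{equation}

\medskip\noindent STEP 2: \textit{A generic choice of parameters.}
We claim that the parameters can be chosen so that:

\smallskip
(i) $0<\tau_0(g_t)<1/(2m_2)$ for all $t$;

(ii) every $\rho_n(a_I+q_n(\alpha))$ is at distance less than $\eta$ from $0$;

(iii) if $\rho_n(u^0_n(y,I,\alpha))\in K^n_j+K^n_j$, then
$\rho_n(u_{n,n'}(y,I,\alpha,\beta))\in O^n_j$ for all $n'>n$ and
$\beta>\alpha$.

\smallskip\noindent
By (i), all numbers $p$ and $u$ of scale $n$ will satisfy $0<\tau_n<1/2$.

Give $\cH'\times\cA^{m_1}$ the weakest topology in which all homomorphisms to
compact groups are continuous. Do the same for $\cB$, requiring $\tau_0$ to be
continuous as well. Any finite product of these groups is covered by countably
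many translates of each of its non-empty open subsets. This has two
consequences. Since $\tau_0(\cB)=\R$ by Lemma \ref{dchain}, every neighborhood
of $0$ in $\cB$ contains elements with $\tau_0>0$. Further, by Baire's theorem,
under a continuous homomorphism of such a product onto $G_n$ the preimage of a
closed nowhere dense set is nowhere dense. We shall apply this to
\[
E_n=\bigcup_j\big((K^n_j+K^n_j)\setminus O^n_j\big).
\]

We construct non-empty open sets $\Omega_0\subset\cH'\times\cA^{m_1}$ and
$\Omega_1,\dots,\Omega_{m_2}\subset\cB$, and radii $r_1,\dots,r_{m_2}>0$. Start
with an $\Omega_0$ on which all $\rho_n(a_I)$ are within $\eta/2$ of $0$. At
stage $t$, let $\Omega_t$ consist of those $g$ for which:
\begin{itemize}
\item $0<\tau_0(g)<1/(2m_2)$;
\item $\operatorname{dist}(\rho_n(\delta^eg),0)<\eta/(2m_2)$ for
$n\le e\le\ell$;
\item $\operatorname{dist}(\rho_n(s\delta^eg),0)<r_{t'}/m_2$ for $n<e\le\ell$
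and $t'<t$.
\end{itemize}
Consider a number $u^0=u^0_n(y,I,\alpha)$ such that the domain of $\alpha$ has
maximum $t$. It involves a term $\delta^ng_{t'}$, because $\alpha$ attains $0$
and $n+R\le\ell$. By Lemmas \ref{schain} and \ref{dchain}, $u^0-sy$ is
therefore a homomorphism of $\cH'\times\cA^{m_1}\times\cB^t$ onto $\cZ_n$.
Hence there is a point of $\Omega_0\times\dots\times\Omega_t$ at which
$\rho_n(u^0)\notin E_n$ for all these numbers. A small ball about a point
outside $E_n$ is, for each $j$, either contained in $O^n_j$ or disjoint from
$K^n_j+K^n_j$. So we can shrink $\Omega_0,\dots,\Omega_t$ and choose $r_t$ so
that, throughout their product, $\rho_n(u^0)\in K^n_j+K^n_j$ implies that
$O^n_j$ contains the $r_t$-ball about $\rho_n(u^0)$.

After the last stage, every point of $\Omega_0\times\dots\times\Omega_{m_2}$
satisfies (i)--(iii). Fix one.

\medskip\noindent STEP 3: \textit{A random perturbation.}
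Replace $h$ by $h+Q^{R+1}h'$ and $g_t$ by $g_t+T^\ell g'_t$. Here $h'$ and the
$g'_t$ are independent and uniformly distributed on the integers with
$|h'|\le N_{R+1}$ and $|g'_t|\le N_\ell$. The numbers $p,u$ of scale $n$ become
numbers $\tilde p,\tilde u\in\cZ_n$, which still satisfy (\ref{rel1}).

With positive Loeb probability, all the values of $\rho_n$ and $\tau_n$ at
these numbers change by less than any prescribed standard amount. Indeed, the
changes are additive in $(h',g'_1,\dots,g'_{m_2})$. Split the box of half the
size into a standard number of internal cells on which the changes are nearly
constant, and translate the largest cell so that it contains $0$. So with
positive probability we still have $0<\tau_n<1/2$ for all $\tilde p,\tilde u$,
and
\begin{equation}\label{stable}
\rho_n(\tilde p)\in K^n_j\Rightarrow\rho_n(p)\in K^n_j,\qquad
\rho_n(u)\in O^n_j\Rightarrow\rho_n(\tilde u)\in O^n_j .
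\end{equation}

Next, each $\tilde p$ or $\tilde u$ of scale $n$ takes any given value with
probability at most $2/N_n$. To see this, choose $t$ with $\alpha(t)=0$ and fix
all the variables except $h'$ and $g'_t$. The coefficient of $g'_t$ is
$Q^nT^{\ell-n}$, and the coefficient of $h'$ is coprime to $T$. So the value
determines $h'$ modulo $T^{\ell-n}$, an event of probability at most
$2T^{n-\ell}$. Given $h'$, it determines $g'_t$, an event of probability at
most $1/N_\ell$.

It follows that these numbers almost surely avoid the exceptional null sets.
Fix a perturbation for which (\ref{stable}) holds and all $\tilde p,\tilde u$
are typical.

\medskip\noindent STEP 4: \textit{The colorings.}
Give the pair $(I,\alpha)$ the color
\[
\kappa(I,\alpha)=\big(c(\tilde p_n(z,I,\alpha))\big)_{n\in[R],\,z\in\cF}.
\]
Gowers' theorem, applied to $\alpha\mapsto\kappa(\cdot,\alpha)$, gives words
$\alpha<\beta$. The choice of $m_1$ then gives $I,I'$ as in (\ref{rel2}) with
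$\kappa(I,\alpha)=\kappa(I',\alpha)$. Thus $\kappa$ has one value on all pairs
formed from $I$ or $I'$ and one of the words $\alpha$, $\beta$,
$\alpha^{(i)}\cup\beta$. Call this value $(\chi_n(z))_{n,z}$.

By (\ref{typ1}) and (\ref{stable}),
\begin{equation}\label{pinK}
\rho_n(p_n(z,I,\alpha))\in K^n_{\chi_n(z)}.
\end{equation}
Together with (ii), this gives (\ref{aprime}).

Suppose that (b) fails for some $n<n'$, $z$, $y$ and $j$. Then (\ref{rel2}) and
(\ref{pinK}) show that $\rho_n(u^0_n(y,I',\alpha))\in K^n_j+K^n_j$. By (iii),
(\ref{stable}) and (\ref{typ2}),
\[
\tilde u_{n,n'}(y,I',\alpha,\beta)=x_1+x_2,\qquad c(x_1)=c(x_2)=j.
\]
The corresponding numbers $\tilde w,\tilde v$ in (\ref{rel1}) both have color
$\chi_{n'}(y)=j$. So $(x_1,x_2,\tilde w,\tilde v)$ is a monochromatic solution
of (\ref{eq2}), contrary to our assumption.
\end{proof}

\section{Topological constructions of solutions}\label{top}

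In this section we prove Proposition \ref{covers}. The solution will be built
from a long sum $y_0+Sy_1+\dots+S^Jy_J$ of rapidly decreasing terms, in which
$y_l$ and $-y_l$ belong to the same members of a cover. The main task is to
move such a sum off the boundaries of the cover.

Fix $k$. We write $\dim$ for topological dimension. The facts (D1)--(D5) about
it are listed in the Appendix.

\begin{definition}
A closed set $Y\subset X$ is \textbf{large} if there is $m>k$ such that, for
every finite-dimensional subspace $P\supset\R^m$, the set
\[
\{h\in X:\dim(Y\cap(P+h))\ge\dim P-k\}
\]
has non-empty interior. Other closed sets are \textbf{small}. A \textbf{piece}
is a non-empty locally closed set in which every non-empty relatively open
subset contains a large closed subset of $X$.
\end{definition}

To \emph{shrink} a piece is to replace it by a non-empty relatively open
subset. The result is again a piece.

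\begin{lemma}\label{piece}
Let $F:X\to\R^k$ be continuous and odd. Then every neighborhood $U$ of $0$
contains a piece on which $F$ vanishes.
\end{lemma}

\begin{proof}
We may take $U$ open. Put $Z=U\cap F^{-1}(0)$. It is enough to show that $Z$
cannot be covered by countably many small sets. Indeed, remove from $Z$ all
relatively open subsets which can be so covered. Their union can be so covered
too, since $X$ is second countable. Hence the remainder is non-empty, and none
of its non-empty relatively open subsets has such a cover. Each of these
subsets is a countable union of closed sets, one of which must be large.

Let $\Sigma=\{\sigma\in\R^{k+1}:\|\sigma\|_\infty=1\}$. Let $\mathcal C$ be the
space of continuous maps $\Phi:\Sigma\times X\to X$ which satisfy
$\Phi(-\sigma,-x)=-\Phi(\sigma,x)$ and have each coordinate bounded. With
uniform convergence of each coordinate, $\mathcal C$ is completely metrizable.
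Call $(\sigma,x)$ a \emph{fixed point} of $\Phi$ if $\Phi(\sigma,x)=x$.

\smallskip
\textit{Every $\Phi\in\mathcal C$ has a fixed point with $F(x)=0$.}
Let $\Phi_m$ be $\Phi$ followed by the projection to $\R^m$, and let
$C>\sup\|\Phi_m\|_\infty$. The map
\[
(u,x)\mapsto\big(F(x),\ x-\|u\|_\infty\Phi_m(u/\|u\|_\infty,x)\big)\in\R^{k+m}
\]
is odd and extends continuously to $u=0$. By the Borsuk--Ulam theorem it
vanishes somewhere on the boundary of $[-1,1]^{k+1}\times[-C,C]^m$. At such a
point $\|x\|_\infty<C$, so $u\in\Sigma$. As $m$ varies these points stay in a
compact subset of $\Sigma\times X$, and any limit point is as required.

\smallskip
\textit{If $Y$ is small and $t\in[k+1]$, the maps without fixed points in
$\{\sigma_t=1\}\times Y$ form a dense open subset of $\mathcal C$.}
Fixed points of a convergent sequence of maps have a subsequence converging to
a fixed point of the limit. This proves openness. For density it suffices to
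approximate a map $\Phi$ with values in some $\R^m$, $m>k$. As $Y$ is small,
there is $P\supset\R^m$ such that $\dim(Y\cap(P+h))<\dim P-k$ for some $h$
arbitrarily close to $0$. The closed set
\[
A=\{\sigma_t=1\}\times(Y\cap(P+h))
\]
has dimension less than $\dim P$. By (D4) there is an arbitrarily small
continuous $\psi:A\to P$ such that $x-h-\Phi(\sigma,x)-\psi(\sigma,x)$ has no
zero on $A$. The sets $A$ and $-A$ are disjoint. Extend $\psi$ oddly to $-A$,
then to $\Sigma\times X$ by Tietze's theorem, and take the odd part. The map
$\Phi+\sigma_th+\psi$ lies in $\mathcal C$ and is close to $\Phi$. Any fixed
point of it in $\{\sigma_t=1\}\times Y$ would belong to $A$, so there is none.

\smallskip
Now let $Y_1,Y_2,\dots$ be small. By Baire's theorem there is
$\Phi\in\mathcal C$, with values in $U$, which has no fixed point in any of the
sets $\{\sigma_t=1\}\times Y_i$. Take a fixed point with $F(x)=0$. After a
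change of sign, $\sigma_t=1$ for some $t$. Then
$x\in Z\setminus\bigcup_iY_i$.
\end{proof}

A \emph{chord} of $Y$ is a difference of two points of a continuum which lies
in $Y$ and in a finite-dimensional affine subspace. Let $\Lambda(Y)$ be the
linear span of the chords of $Y$.

\begin{lemma}\label{span}
If $Y$ is a piece, then $\Lambda(Y)$ is closed and has codimension at most $k$.
\end{lemma}

\begin{proof}
Let $P_1\subset X$ be a subspace of dimension $k+1$. For a sufficiently large
finite-dimensional $P\supset P_1$, the set $Y$ contains a compact subset of a
coset of $P$ of dimension at least $\dim P-k$, by largeness and (D1). By (D2),
a fiber of its projection along $P_1$ contains a non-degenerate continuum. So
$\Lambda(Y)\cap P_1\ne0$, which bounds the codimension.

The continua which occur in the definition of a chord form a Borel set in the
Polish space of compact subsets of $Y$. So the set of chords is analytic, and
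so is its span. The projection along $\Lambda(Y)$ onto a finite-dimensional
complement has an analytic graph. It is therefore Borel, and hence continuous
\cite[14.12 and 9.10]{kechris}.
\end{proof}

For a finite-dimensional subspace $\Gamma$, a \emph{$\Gamma$-ball} is a
translate of a closed ball of positive radius in $\Gamma$. Put $J=5(k+1)^2$.

\begin{lemma}\label{sum}
Let $1\le\gamma\le k^2+1$, and let $Y_0,\dots,Y_J$ be pieces such that
\[
\Lambda(Y_l)+S^\gamma\Lambda(Y_{l+\gamma})=X\qquad(1\le l\le J-\gamma).
\]
Then $Y_0+SY_1+\dots+S^JY_J$ is not meager.
\end{lemma}

\begin{proof}
Write $D_l=S^lY_l$. By largeness, $Y_0+\R^m$ has non-empty interior for some
$m$. So the sum of $Y_0$ and any $\R^m$-ball is not meager. It remains to find
an $\R^m$-ball in $D_1+\dots+D_J$.

Choose a finite-dimensional $P\supset\R^m$ so large that two conditions hold.
First, each $D_l$ contains a compact subset of a coset of $P$ of dimension at
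least $\dim P-k$. Second, for each $1\le l\le J-\gamma$, the space $\R^m$ is
contained in the span of the chords of those continua in $D_l$ or
$D_{l+\gamma}$ which lie in cosets of $P$. The second condition can be met
because $\Lambda(D_l)+\Lambda(D_{l+\gamma})=X$.

By Lemma \ref{flat}, the sum of the first $(k+1)(k+2)$ of the sets
$D_1,\dots,D_J$ contains a $\Gamma$-ball $B$, where $\Gamma$ has codimension at
most $k$ in $P$. Declare their indices \emph{used}. Call an unused index $l$
\emph{active} if $D_l$ contains a continuum which lies in a coset of $P$ but
not in a coset of $\Gamma$.

Suppose that there are $k$ active indices, and let $C$ be the sum of $k$
corresponding continua. Lemma \ref{segment}, applied in $P/\Gamma$, shows that
$\Gamma+C$ contains a $\Gamma'$-ball, where
$\Gamma\subsetneq\Gamma'\subset P$. Countably many translates of the compact
set $B+C$ cover $\Gamma+C$. By Baire's theorem $B+C$ contains a $\Gamma'$-ball.
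Declare these $k$ indices used, replace $\Gamma$ by $\Gamma'$, and repeat.

The process stops after at most $k$ rounds. At that time at most
\[
(k+1)(k+2)+k^2+k=2(k+1)^2
\]
indices are used or active. Since $J-\gamma>4(k+1)^2$, there is $l$ such that
neither $l$ nor $l+\gamma$ is among them. The second condition on $P$ now gives
$\R^m\subset\Gamma$.
\end{proof}

Aperiodicity enters only through the next lemma.

\begin{lemma}\label{gap}
Let $\Lambda,\Lambda'\subset X$ be closed subspaces of codimension at most $k$.
Then $\Lambda+S^\gamma\Lambda'=X$ for some $1\le\gamma\le k^2+1$.
\end{lemma}

\begin{proof}
Let $N,N'$ be their annihilators in the dual of $X$. They generate a finitely
generated torsion-free, hence free, module over $\R[S]$. Fix a basis, and
define the degree of an element as the largest degree of its coordinates.
Elements of distinct degrees are linearly independent over $\R$. So at most $k$
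degrees occur in $N\setminus\{0\}$, and at most $k$ in $N'\setminus\{0\}$. If
the closed subspace $\Lambda+S^\gamma\Lambda'$ is proper, there is a non-zero
$\lambda\in N$ with $\lambda\circ S^\gamma\in N'$. Then $\gamma$ is one of at
most $k^2$ differences of degrees.
\end{proof}

\begin{proof}[Proof of Proposition \ref{covers}]
By Ramsey's theorem there is $R$ with the following property. Whenever the
pairs in $[R]$ are colored with $k^2+1$ colors and the $(J+1)$-element subsets
with $k$ colors, some $(J+2)$-element set is homogeneous for both colorings.

Put $|x|=\sum_i2^{-i}\min(1,|x_i|)$, and let the distance to the empty set be
$1$. Consider the odd maps
\[
F_n(x)=\big(\operatorname{dist}(x,L^n_j)
-\operatorname{dist}(-x,L^n_j)\big)_{j=1}^k .
\]
We construct pieces $Y_n\subset F_n^{-1}(0)$ and radii $r_n>0$ for
$n=1,\dots,R$ in turn. All the properties below are preserved when pieces are
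shrunk.

At stage $n$, use Lemma \ref{piece} to choose $Y_n$ so close to $0$ that
\begin{equation}\label{tiny}
|S^ly|<r_i/R\qquad(y\in Y_n,\ 1\le l\le J+1,\ i<n).
\end{equation}
Take a point of $Y_n$ which belongs to as few of the sets $L^n_j$ as possible.
Choose $r_n$ so that the $2r_n$-ball about it misses the other sets $L^n_j$,
and intersect $Y_n$ with the open $r_n$-ball about it. By minimality,
\begin{equation}\label{near}
y\in Y_n,\quad x\in L^n_j,\quad |x-y|<r_n\quad\Longrightarrow\quad y\in L^n_j.
\end{equation}
Shrink $Y_n$ so that the codimension of $\Lambda(Y_n)$ is as large as possible.
Further shrinking does not change $\Lambda(Y_n)$. For each $i<n$, Lemmas
\ref{span} and \ref{gap} give $\gamma(i,n)\in[k^2+1]$ with
$\Lambda(Y_i)+S^{\gamma(i,n)}\Lambda(Y_n)=X$.

Call a set $I=\{n_0<\dots<n_J\}$ \emph{good} if $\gamma$ is constant on its
pairs. Go through the good sets with $n_J=n$ one by one. By Lemma \ref{sum},
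the set $\sum_lS^lY_{n_l}$ contains a point outside the boundaries of all the
$L^{n_0}_j$. This point is interior to one of them, say $L^{n_0}_{j(I)}$.
Shrink the pieces and decrease $r_n$ so that
\begin{equation}\label{ball}
\sum_{l=0}^JS^lY_{n_l}+\{x:|x|<r_{n_J}\}\subset L^{n_0}_{j(I)}.
\end{equation}
This completes stage $n$.

Put $j(I)=1$ for the sets which are not good. By the choice of $R$ there are
$n_0<\dots<n_{J+1}$ such that $\{n_0,\dots,n_J\}$ and $\{n_1,\dots,n_{J+1}\}$
are good and have the same color $j$. Choose $y_l\in Y_{n_l}$ and put
\[
\zeta=-y_0,\qquad \upsilon=\sum_{l=0}^JS^ly_{l+1}.
\]
By (\ref{ball}), $\upsilon\in L^{n_1}_j$. By (\ref{tiny}) and (\ref{ball}), the
point
\[
S\upsilon-\zeta=\sum_{l=0}^JS^ly_l+S^{J+1}y_{J+1}
\]
is interior to $L^{n_0}_j$. By (\ref{tiny}) its distance from $y_0$ is less
than $r_{n_0}$, so (\ref{near}) gives $y_0\in L^{n_0}_j$. Finally
$F_{n_0}(y_0)=0$, and therefore $\zeta\in L^{n_0}_j$.
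\end{proof}

\section{Comparison with the theorem of Fox and Kleitman}\label{comp}

\begin{proof}[Proof of Corollary \ref{all}]
For $d\le3$ the conjecture holds by \cite{rado,FK}. For $d=4$ it fails by
Theorem \ref{main}. Suppose that (\ref{general}) is $k$-regular and not
regular. Replace $a_dx_d$ by $tx_d+(a_d-t)x_{d+1}$. The new equation is
$k$-regular, since we may take $x_{d+1}=x_d$. For all but finitely many
$t\in\Q$, no non-empty set of its coefficients has sum zero. So failure for $d$
implies failure for $d+1$.
\end{proof}

By \cite{FK}, the equation $x+y=sz$ with $s\ge3$ is not $24$-regular in $\N$.
We now show that no such bound holds modulo primes. In two variables there is a
bound: if $r\ne0,1$, the chains $x,rx,r^2x,\dots$ in $\F_p\setminus\{0\}$ are
cycles, and three colors suffice to separate every $x$ from $rx$. Thus the
number of variables in Theorem \ref{modular} is also the least possible.

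\begin{proof}[Proof of Theorem \ref{modular}]
Apply Theorem \ref{main} for $12k$ colors, with $T=p$. Suppose that some
$k$-coloring of $\F_p\setminus\{0\}$ has no monochromatic solution of
$x+y=sz$. Refine it to a $6k$-coloring in which the color of $x$ always differs
from the colors of $-x$ and $sx$. Write a natural number as $x=p^{\nu(x)}x'$
with $p\nmid x'$. Color it by the refined color of $x'\bmod p$ and by the
parity of $\lfloor\nu(x)/R\rfloor$.

Let $x_1,\dots,x_4$ be a monochromatic solution of (\ref{eq}), and let $\nu$ be
the least of $\nu(x_1),\nu(x_2),\nu(x_3)$. The refined coloring prevents
cancellation of the leading terms in $x_1+x_2-sx_3$. So this number has
$p$-adic valuation $\nu$. It equals $M(x_4-x_3)$, and hence $x_4-x_3$ has
valuation $\nu-R<\nu(x_3)$. Thus $\nu(x_4)=\nu-R$. This contradicts the
equality of parities.
\end{proof}

\section{Appendix}

We begin with the two lemmas used in Section \ref{solv}.

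\begin{lemma}\label{closed}
Let a subgroup $\mathcal D\subset{}^*\Z$ be an intersection of countably many
internal sets. Let $\phi$ be a homomorphism from $\mathcal D$ to a compact
metrizable abelian group $G$, such that $\theta\circ\phi$ is elementary for all
$\theta\in\widehat G$. Then $\phi(\mathcal D)$ is closed. In particular, $\phi$
is onto if $\theta\circ\phi\neq0$ for all $\theta\ne0$.
\end{lemma}

\begin{proof}
Write $\theta(\phi(x))=\st(\alpha_\theta x\bmod1)$. Let $g$ lie in the closure
of the image. Consider the conditions defining $\mathcal D$, together with the
conditions that $\alpha_\theta x$ is within $1/m$ of $\theta(g)$ modulo $1$,
for $\theta\in\widehat G$ and $m\in\N$. These countably many internal
conditions are finitely satisfiable. By saturation they have a common solution
$x$, and $\phi(x)=g$.
\end{proof}

\begin{lemma}\label{fourier}
Let $N\in{}^*\N$, and let $A_1,\dots,A_k$ be internal subsets of
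${}^*\Z/N{}^*\Z$. There is a homomorphism $\rho$ of this group onto a compact
metrizable abelian group $G$, with $\theta\circ\rho$ elementary for all
$\theta\in\widehat G$, and there are closed sets $K_j\subset G$ and open sets
$O_j$ with $\overline{O_j}=K_j+K_j$, such that for Loeb almost every $x$
\[
x\in A_j\Rightarrow\rho(x)\in K_j,\qquad
\rho(x)\in O_j\Rightarrow x\in A_j+A_j .
\]
\end{lemma}

\begin{proof}
Put $\widehat{A_j}(\theta)=N^{-1}\sum_{x\in A_j}e^{-2\pi i\theta x/N}$. By
Parseval's identity at most $\eta^{-2}$ of these coefficients exceed $\eta$ in
modulus. So the residues $\theta$ for which some $\widehat{A_j}(\theta)$ is not
infinitesimal generate a countable group. Let $G$ be its dual, and put
$\rho(x)(\theta)=\st(\theta x/N\bmod1)$. Non-trivial characters have mean zero.
Hence $\rho$ carries Loeb measure to Haar measure, and it is onto by Lemma
\ref{closed}.

The image of the restriction of Loeb measure to $A_j$ has a density
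$f_j:G\to[0,1]$, with Fourier coefficients $\st\widehat{A_j}(\theta)$. Let
$K_j$ be the support of this measure. The first implication follows. The
function $f_j*f_j$ is continuous and has support $K_j+K_j$. Let $O_j$ be the
set where it is positive. The number of representations of $x$ in $A_j+A_j$,
divided by $N$, is
\[
r_j(x)=\sum_\theta\widehat{A_j}(\theta)^2e^{2\pi i\theta x/N}.
\]
The terms with $|\widehat{A_j}(\theta)|\le\eta$ contribute at most $\eta$ in
$L^2$. Letting the standard number $\eta$ tend to $0$, we get
$\st r_j=(f_j*f_j)\circ\rho$ almost everywhere. This gives the second
implication.
\end{proof}

We use the following classical facts about finite-dimensional separable metric
spaces \cite{engelking,HW}.

\begin{itemize}
\item[(D1)] A countable union of closed sets of dimension at most $r$ has
dimension at most $r$.
\item[(D2)] If $A$ is compact, $f:A\to B$ is continuous and $\dim A>\dim B$,
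then some fiber of $f$ has positive dimension, and so contains a non-degenerate
continuum.
\item[(D3)] We have $\dim(A\times[0,1])\le\dim A+1$, with equality if $A$ is
compact and non-empty.
\item[(D4)] If $\dim A<r$, every continuous map $A\to\R^r$ is a uniform limit
of continuous maps without zeros.
\item[(D5)] Let $A$ be compact, and let $f:A\to B$ be continuous with fibers of
dimension at most $1$. If $r\ge0$, $\dim B\le r$ and
$\dim\{y:\dim f^{-1}(y)=1\}\le r-1$, then $\dim A\le r$. This is a case of
Va\u\i n\v ste\u\i n's theorem on dimension-lowering maps
\cite[Section 4.3]{engelking}.
\end{itemize}

We also use the theorem of Banakh, Jab\l o\'nska and Jab\l o\'nski \cite{BJJ}:

\smallskip\noindent
\textit{If the continua $C_1,\dots,C_r\subset\R^r$ contain $0$ and there are
linearly independent vectors $e_i\in C_i$, then $C_1+\dots+C_r$ has non-empty
interior.}

\begin{lemma}\label{segment}
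The sum of $q\ge1$ non-degenerate continua in a real vector space of dimension
at most $q$ contains a non-degenerate segment.
\end{lemma}

\begin{proof}
Translate the continua $C_1,\dots,C_q$ so that they contain $0$. For
$I\subset[q]$ let $P_I$ be the span of $\bigcup_{i\in I}C_i$. Choose a minimal
non-empty $I$ with $\dim P_I\le|I|$. Then $\dim P_I=|I|$, and
$\dim P_{I'}\ge|I'|$ for all $I'\subset I$. By Rado's theorem on independent
transversals \cite{rado42}, these inequalities guarantee linearly independent
vectors $e_i\in C_i$, $i\in I$. So $\sum_{i\in I}C_i$ has non-empty interior in
$P_I$.
\end{proof}

\begin{lemma}\label{flat}
Let $P$ be a real vector space with $k<\dim P<\infty$. The sum of $(k+1)(k+2)$
compact subsets of $P$, each of dimension at least $\dim P-k$, contains a
$\Gamma$-ball for some subspace $\Gamma$ of codimension at most $k$.
\end{lemma}

\begin{proof}
Divide the sets into $k+2$ groups of size $k+1$, with sums
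$E_1,\dots,E_{k+2}$. The dimensions of the partial sums $E_1+\dots+E_i$ do not
decrease, and they take at most $k+1$ values. So for some $i$ the set
$A=E_1+\dots+E_i$ satisfies $\dim(A+E_{i+1})=\dim A=:r$.

Let $P_1\subset P$ have dimension $k+1$. By (D2), each of our sets contains a
non-degenerate continuum in a coset of $P_1$. By Lemma \ref{segment},
$E_{i+1}$ contains a segment with direction in $P_1$. Hence the directions of
the segments in $E_{i+1}$ span a subspace $\Gamma$ of codimension at most $k$.
Choose a basis $v_1,\dots,v_q$ of $\Gamma$ among these directions, and extend
it to a basis of $P$. By (D1),
\begin{equation}\label{line}
\dim(A+\R v_t)\le r\qquad(1\le t\le q).
\end{equation}

We show by induction on $t\le q$ that $A\supset A_t+B_t$. Here $B_t$ is a
non-degenerate box in the span of $v_1,\dots,v_t$, and $A_t$ is a non-empty
compact set of dimension $r-t$ in the span of the remaining basis vectors. For
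$t=0$ take $A_0=A$. Given $A_t$, let $A'$ be its coordinate projection along
$v_{t+1}$. The set $A+\R v_{t+1}$ contains a copy of $A'\times\R\times B_t$. By
(\ref{line}) and (D3), $0\le\dim A'\le r-t-1$. By (D5), the points of $A'$
whose fibers in $A_t$ contain a segment form a set of dimension $r-t-1$. This
set is the union of the compact sets
\[
\{y\in A': y+[a,b]v_{t+1}\subset A_t\},\qquad a<b\text{ rational}.
\]
By (D1) one of them has dimension $r-t-1$. Take it as $A_{t+1}$, and put
$B_{t+1}=B_t+[a,b]v_{t+1}$.

The case $t=q$ gives a $\Gamma$-ball in $A$, and hence in the whole sum.
\end{proof}

\end{document}
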